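\documentclass[11pt]{amsart}
\usepackage{palatino,amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\PP{{\textbf P}}
\def\OO{\mathcal{O}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cB{\mathcal{B}}
\def\cG{\mathcal{G}}
\def\cP{\mathcal{P}}
\def\mm{\overline{\mathcal{M}}}
\def\mt{\widetilde{\mathcal{M}}}
\def\KK{\mathfrak{K}}
\def\Sym{\mathrm{Sym}}
\def\Res{\mathrm{Res}}
\def\vir{\mathrm{vir}}

\begin{document}

\title{The Kodaira dimension of $\mm_{21}$ and the slope of $\mm_{13}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The \emph{slope} of an effective divisor $D\equiv a\lambda-\sum_i b_i\delta_i$ on $\mm_g$ with all $b_i>0$ is the number $s(D):=a/\min_i b_i$, and $s(\mm_g)$ denotes the infimum of these numbers. The canonical class has slope $13/2$, so this invariant governs the Kodaira dimension of the moduli space. Its order of magnitude for large $g$ has recently been found in \cite{BG}. Its exact value has been known only for $g\leq 11$ (see \cite{HMo}, \cite{FP} and the table in \cite{F1}, Section 5).

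The space $\mm_g$ is uniruled for $g\leq 16$ (see \cite{FV} and the references there) and of general type for $g\geq 22$ (cf. \cite{HM}, \cite{EH1}, \cite{FJP2}). Farkas \cite{F2} has just proved that $\mm_{19}$ and $\mm_{20}$ are of general type. His paper also announces the case $g=21$, but explains in Section 0.1 that in this genus it offers only a virtual calculation, because the contribution of non-locally free sheaves is not controlled. Our first result settles this case.

\begin{theorem}\label{main21}
The moduli space $\mm_{21}$ is of general type. Consequently $\mm_g$ is of general type for every $g\geq 19$.
\end{theorem}

Our second result determines the slope in a genus in which the general curve no longer lies on a $K3$ surface.

\begin{theorem}\label{main13}
One has $s(\mm_{13})=27/4$. The infimum is attained by a component of the Mukai-Petri divisor, consisting of curves $C$ which carry a stable rank $2$ bundle $E$ with $\det(E)=K_C$ and $h^0(E)\geq 8$ such that the map
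$$\mu_E:\Sym^2H^0(C,E)\rightarrow H^0(C,\Sym^2E)$$
is not injective.
\end{theorem}

The Mukai-Petri divisor was introduced in \cite{FJP1}, where its slope is stated to be $4109/610<27/4$. Theorem \ref{main13} corrects this value. The conclusion of \emph{loc.\ cit.} that $s(\mm_{13})<6+10/13$ remains true. Our lower bound for $s(\mm_{13})$ comes from an explicit pencil and does not depend on our class calculations.

Both theorems follow from a study of the non-abelian Brill-Noether varieties
$$B^k(C):=\{E\in SU_C(2,K_C): h^0(C,E)\geq k\},$$
of expected dimension $\rho:=3g-3-\binom{k+1}{2}$. Teixidor \cite{Te} proved that on a general curve $\mu_E$ is injective for every semistable $E$. Except in Section 4, we fix integers satisfying
\begin{equation}\label{range}
k\geq 8,\qquad \rho\geq 0,\qquad g\leq 4k-18.
\end{equation}
Over an open set $\mt_g$ which agrees with $\cM_g\cup\Delta_0$ in codimension $1$, these varieties form a projective family $\sigma:\cB\rightarrow \mt_g$. It carries a virtual fundamental class and a virtual relative canonical class $L$. We write $\delta:=\delta_0$ and $\kappa:=12\lambda-\delta$, and set
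$$\KK_{g,k}:=\sigma_*\bigl(L^{\rho+1}\cap[\cB]^{\vir}\bigr)\in CH^1(\mt_g)=\mathbb Q\lambda\oplus\mathbb Q\delta.$$
The idea of considering this class and of applying Viehweg's weak positivity theorem to it is due to Farkas \cite{F2}. It is a rank $2$ counterpart of pulling back divisors under the map $[C]\mapsto [W^1_d(C)]$ studied in \cite{F1}.

\begin{theorem}\label{psef}
Under the assumptions (\ref{range}), the class $\KK_{g,k}$ is pseudo-effective. If $\rho=0$, it is represented by an effective $\mathbb Q$-divisor supported on the locus over which $\sigma$ is not \'etale.
\end{theorem}

The usual difficulty with a virtual class is that the fibre dimension may jump over a divisor in moduli. In \cite{FJP1} and \cite{FJP2} this is ruled out by long degeneration arguments. We do not rule it out. Instead we use invariant theory to show that the obstruction sheaf is nef along every fibre of $\sigma$, so that excess components can only contribute positively.

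We compute $\KK_{g,k}$ by a closed formula which takes the non-locally free sheaves into account. Define polynomials $H_m(s,n)$ and $\tau(s,n)$ by
$$\sum_m H_mz^m=\Bigl(\frac{1+z}{1-z}\Bigr)^{n/2}\exp\Bigl(\frac{sz}{1-z^2}\Bigr),\qquad \tau:=\det\bigl(H_{k+1-2i+l}\bigr)_{1\leq i,l\leq k}.$$
Up to normalization, $\tau$ is an Umemura polynomial of the fifth Painlev\'e equation (cf. \cite{NY}). We put $M:=\binom{k+1}{2}$ and $j:=\rho+1$, and
$$Z_i(y):=(-1)^M2^{k+2-2g}\sum_{n\geq 1}\partial_s^{\,i}\bigl(\tau(s,n)\,e^{y(n+s)}\bigr)_{|s=0}.$$
This series converges for $\mathrm{Re}(y)<0$ and extends meromorphically. For a Laurent series $Z$ at $y=0$, we denote by $\{Z\}$ the coefficient of $y^j/j!$.

\begin{theorem}\label{class}
Set $a:=\{Z_{g+1}\}$, $b:=\{Z''_{g+1}\}$, $c:=\{yZ_g\}$, $d:=\{Z_g'+(10+2y^2)Z_{g-1}\}$, and
$$\beta:=\frac{ga-b/g-4c+d}{g-2},\qquad \alpha:=\frac{8c-2d-(g+3)\beta}{g-1}.$$
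Then
$$\KK_{g,k}=(7-k)^{j}\ \frac{\alpha\kappa+\beta\delta}{24}+(7-k)^{j-1}c\,(7\lambda-\delta).$$
\end{theorem}

In particular, we find
$$\KK_{13,8}=54\lambda-8\delta\quad\mbox{ and }\quad \KK_{21,10}=4374\,(26512217\lambda-4134317\delta).$$
The second formula confirms the virtual calculation in \cite{F2}. The method does not decide the Kodaira dimension of $\mm_{17}$ and $\mm_{18}$, which are now the only open cases. It does give slopes below the Brill-Noether value $6+12/(g+1)$ in these genera:

\begin{corollary}\label{bounds}
One has $s(\mm_{14})\leq 2396/355$, $s(\mm_{17})<6.557$ and $s(\mm_{18})<6.567$.
\end{corollary}

The paper is organized as follows. In Section 1 we construct $\cB$ and prove Theorem \ref{psef}. In Section 2 we extend Witten's residue formula \cite{W} to degree one over the moduli space of irreducible stable curves, using the stable pairs of Thaddeus \cite{Th1}. In Section 3 we deduce Theorems \ref{class} and \ref{main21}. Section 4 contains the lower bound in genus $13$. We work over $\mathbb C$ and all cycle classes have rational coefficients.

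\section{Positivity of the virtual canonical class}

Let $\cM_g^{\circ}$ be the stack of irreducible stable curves with at most one node. We denote by $\mt_g\subset\cM_g^{\circ}$ the open set of automorphism-free curves satisfying the condition
\begin{equation}\label{bn}
h^0(A)\,h^1(A)\leq g+1\ \mbox{ for every torsion-free sheaf } A \mbox{ of rank } 1.
\end{equation}
Its complement has codimension at least $2$. Indeed, smooth curves having a linear series with Brill-Noether number at most $-2$ form a locus of codimension at least $2$ (cf. \cite{EH2}), and a general irreducible nodal curve satisfies the Brill-Noether theorem (cf. \cite{GH}). After removing a further subset of codimension $2$, we fix on the universal curve $\pi$ a relative effective divisor $P$ of large degree which avoids the nodes.

\begin{definition}
A \emph{symplectic sheaf} on $[C]\in\cM_g^{\circ}$ is a torsion-free sheaf $E$ of rank $2$ with $\chi(E)=0$, together with a non-zero alternating form $E\otimes E\rightarrow\omega_C$.
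\end{definition}

The induced map $E\rightarrow E^*:=\mathcal{H}om(E,\omega_C)$ is injective, hence bijective since $\chi(E^*)=0$. Thus the form vanishes at no smooth point, and so it is unique up to a scalar. Its existence is a closed condition on $E$.

By \cite{Fal}, Section 3, if $E$ is not locally free at the node $xy=t$, then the stack of symplectic sheaves is smooth-locally given by the equation $\det(X)=t$, where $X$ is a $2\times 2$ matrix. This stack is therefore smooth. It is flat over $\cM_g^{\circ}$ with reduced fibres, and the non-locally free sheaves have codimension $4$. We denote by $\cN\rightarrow\mt_g$ its stable locus. This is a $\mu_2$-gerbe, and we compute degrees on its coarse space.

\begin{lemma}\label{sub}
Let $[C]\in\mt_g$ and let $E$ be a semistable symplectic sheaf on $C$ with $h^0(E)\geq k$. Then $E$ is stable, and the sections of a rank $1$ subsheaf $A\subset E$ satisfy no non-zero quadratic relation.
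\end{lemma}

\begin{proof}
We may assume that $A$ is saturated. Then $E/A=A^*$, so $h^0(A)+h^1(A)\geq k$, and $h^0(A)\leq h^1(A)$ by semistability. If $h^0(A)\geq 4$, then $h^0(A)h^1(A)\geq 4(k-4)\geq g+2$, contradicting (\ref{bn}). Hence $h^0(A)\leq 3$ and $\chi(A)\leq -2$, so $E$ is stable.

A quadratic relation would have the form $s_1^2=s_0s_2$. The function $s_1/s_0$ would then have degree at most $(g-3)/2$ on the normalization of $C$. Pushing this pencil forward to $C$ gives a sheaf with $h^0\geq 2$ and $h^1\geq (g+3)/2$, which again contradicts (\ref{bn}).
\end{proof}

We recall Mukai's description \cite{Mu} of the Brill-Noether locus. The residue pairing makes $\mathcal W:=\pi_*\bigl(E(P)/E(-P)\bigr)$ a symplectic bundle on $\cN$. The subbundles $\Lambda_1:=\pi_*E(P)$ and $\Lambda_2:=\pi_*\bigl(E/E(-P)\bigr)$ are Lagrangian, and their fibres meet in $H^0(E)$. We let $\cB\subset\cN$ be the locus where $\dim(\Lambda_1\cap\Lambda_2)\geq k$. By Lemma \ref{sub}, it is projective over $\mt_g$.

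Let $\cG:=G(k,\Lambda_1)$, with tautological subbundle $V$, and let $Z\subset\cG$ be defined by the condition $V\subset\Lambda_2$. Then $Z$ is the inverse image, under the section $\Lambda_2$, of the smooth subvariety $\{V\subset\Lambda\}$ of the Lagrangian Grassmann bundle $LG(\mathcal W)$ over $\cG$. We write $N$ for the normal bundle of this subvariety, so that $N^{\vee}=V\cdot\Lambda_2\subset\Sym^2\Lambda_2$ along $Z$. The class $[\cB]^{\vir}$ is the push-forward to $\cB$ of the intersection of the normal cone $C_{Z/\cG}\subset N$ with the zero section.

For odd $m$ we set $p_m:=\frac{m!}{2}\,\mathrm{ch}_m(R\pi_*E)$. The Schur function of the partition $(k,k-1,\ldots,1)$ is a polynomial $\tau(p_1,p_3,\ldots)$ in the odd power sums, and $2^k\tau$ is the Schur $Q$-function of the same partition (cf. \cite{Mac}, III.8). The Lagrangian degeneracy formula \cite{FuP} shows that the image of $[\cB]^{\vir}$ in the Chow group of $\cN$ is
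\begin{equation}\label{bclass}
(-1)^M2^k\,\tau(p_1,p_3,\ldots).
\end{equation}

On the locally free locus, the relative cotangent bundle of $\cN$ is $\pi_*\Sym^2E$. If $\psi:=c_1(\omega_{\pi})$ and $\psi/2\pm\xi$ are the Chern roots of $E$, Grothendieck-Riemann-Roch gives
$$2p_1=\pi_*(\xi^2)-\frac{\kappa}{12}+\frac{\delta}{6},\qquad c_1(\omega_{\cN/\mt_g})=4\pi_*(\xi^2)+3\lambda=8p_1+7\lambda-\delta.$$
We define
\begin{equation}\label{L}
L:=c_1(\omega_{\cN/\mt_g})-(k+1)p_1=(7-k)p_1+7\lambda-\delta.
\end{equation}
The theta class $-2p_1$ is ample on each fibre (see \cite{NR} for the nodal ones), so $L$ is $\sigma$-ample.

The following observation takes the place of a transversality theorem in codimension $1$. For a smooth point $x\in C$, the form on $E$ followed by evaluation at $x$ defines a skew map $d_x:H^0(E)\rightarrow H^0(E)^{\vee}$. We view an element $q\in\Sym^2H^0(E)$ as a map $H^0(E)^{\vee}\rightarrow H^0(E)$.

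\begin{lemma}\label{traces}
Let $[C,E]\in\cB$, and let $0\neq q\in\Sym^2H^0(E)$ have image zero in $\Sym^2E_x$ for general $x\in C$. Then there are smooth points $x_1,\ldots,x_m\in C-P$ such that
$$\mathrm{tr}\bigl(q\,d_{x_1}\,q\,d_{x_2}\cdots q\,d_{x_m}\bigr)\neq 0.$$
\end{lemma}

\begin{proof}
Otherwise the operators $qd_x$ generate an algebra of nilpotent endomorphisms. They preserve $H:=\mathrm{Im}(q)$, so by Engel's theorem they annihilate a vector $0\neq s\in H$. Since $\mathrm{Ker}(q)=H^{\perp}$, this means that $s\wedge s'=0$ for all $s'\in H$. Thus $H$ generates a subsheaf of rank $1$, and $q\in\Sym^2H$ is a quadratic relation among its sections. This contradicts Lemma \ref{sub}.
\end{proof}

The inequalities (\ref{range}) imply $\binom{k+2}{2}>3g-3$. By Teixidor's theorem, over a general curve we therefore have $h^0(E)=k$ on $\cB$, and $Z=\cB$ is cut out transversally. We denote by $\cB_h$ the closure of the generic fibre of $\sigma$, so that $[\cB]^{\vir}-[\cB_h]$ is supported over a proper closed subset of $\mt_g$.

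\begin{proposition}\label{vertical}
The class $\KK_{g,k}-\sigma_*(L^{\rho+1}\cap[\cB_h])$ is effective.
\end{proposition}

\begin{proof}
Let $C'$ be a component of $C_{Z/\cG}$ whose support $Z'$ maps onto a divisor $D\subset\mt_g$. Its contribution is a multiple of $D$, and we must show that the coefficient is non-negative.

The cone $C'$ is invariant under translation by the image of $T_{\cG}\rightarrow N$ (cf. \cite{BF}, Lemma 3.2). After replacing $Z'$ by a birational modification and $C'$ by its strict transform, we may assume that the saturation of this image is a subbundle of $N$, with quotient $Q$. Then $C'$ is the inverse image of a cone $C''\subset Q$, and $0_N^![C']=0_Q^![C'']$.

An element $q\in V\cdot\Lambda_2$ in a fibre of $Q^{\vee}$ annihilates $T_{\cG}$. It annihilates the deformations of $V$ inside $\Lambda_1$, so it lies in $V\cdot H^0(E)$. It also annihilates the deformations obtained by regluing $E$ with a simple pole at a smooth point $x$, so its image in $\Sym^2E_x$ is zero.

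We now restrict to the fibre over a general point $[C]\in D$, which is projective. The traces in Lemma \ref{traces} are homogeneous regular functions on the total space of $\Sym^2\Lambda_1$, hence on that of $Q^{\vee}$. They have no common zero outside the zero section of $Q^{\vee}$. It follows that $Q$ is nef on this fibre, and so is $Q\oplus L^{\oplus(\rho+1)}$. The coefficient of $D$ is the intersection number of the fibre of $C''$ with the zero section of this bundle. By the Fulton-Lazarsfeld theorem, a cone in a nef bundle meets the zero section non-negatively (cf. \cite{La}, Section 8.2).
\end{proof}

\begin{proposition}\label{horizontal}
The class $\sigma_*(L^{\rho+1}\cap[\cB_h])$ is pseudo-effective.
\end{proposition}

\begin{proof}
Let $X\subset LG(\mathcal W)$ be the relative Schubert variety $\{\Lambda:\dim(\Lambda\cap\Lambda_1)\geq k\}$ over $\cN$. It is normal and Cohen-Macaulay. Away from codimension $2$, the intersection $V:=\Lambda\cap\Lambda_1$ has rank $k$, the normal bundle of $X$ is $\Sym^2V^{\vee}$, and $\det(V)^{2}=\det(\Lambda)\otimes\det(\Lambda_1)$. Hence the reflexive square of $\omega_X$ is invertible.

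The scheme $\cB$ is the intersection of $X$ with the section $\Lambda_2$, which has normal bundle $N':=\Sym^2\Lambda_2^{\vee}$, of rank $r$, say. Locally, the Koszul complex of this section maps to $\OO_{\cB_h}$. Dualizing gives a morphism
$$\omega_{\cB_h}=\mathcal{E}xt^r_X(\OO_{\cB_h},\omega_X)\longrightarrow\bigl(\omega_X\otimes\det N'\bigr)_{|\cB},$$
which on the generic fibre is the adjunction isomorphism. We compose it with the trace map of the normalization $\cB^{\nu}\rightarrow\cB_h$ and take squares. This shows that
\begin{equation}\label{sub-adj}
L-K_{\cB^{\nu}/\mt_g}\ \mbox{ is an effective vertical } \mathbb Q\mbox{-divisor on }\cB^{\nu}.
\end{equation}

Let $f:Y\rightarrow\mt_g$ be a resolution of $\cB^{\nu}$. For divisible $m$ we obtain an injection $f_*(\omega_f^{m})\rightarrow\sigma_*\OO_{\cB^{\nu}}(mL)$ which is generically bijective. The first sheaf is the restriction of a weakly positive sheaf on a smooth compactification of $\mt_g$ (cf. \cite{Vi}, Theorem III), so its determinant is pseudo-effective. The same then holds for the second sheaf. Since $L$ is $\sigma$-ample,
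$$c_1\bigl(\sigma_*\OO_{\cB^{\nu}}(mL)\bigr)=\frac{m^{\rho+1}}{(\rho+1)!}\ \sigma_*\bigl(L^{\rho+1}\cap[\cB_h]\bigr)+O(m^{\rho}),$$
and we let $m$ tend to infinity.
\end{proof}

\noindent\emph{Proof of Theorem \ref{psef}.} We combine Propositions \ref{vertical} and \ref{horizontal}. When $\rho=0$, the class $K_{\cB^{\nu}/\mt_g}$ is represented by the ramification divisor, and we use (\ref{sub-adj}) directly. \hfill $\Box$

\section{A residue formula over the moduli space of curves}

Let $F$ be a homogeneous polynomial in $p_1,p_3,\ldots$ which is divisible by $\tau$. By (\ref{bclass}), it defines a class supported on $\cB$, whose push-forward to $\mt_g$ we denote by $\int F$. We make the substitution
\begin{equation}\label{subst}
p_m=n+ms+m(m-1)u+m(m-1)(m-2)v.
\end{equation}
For $u=v=0$, the Jacobi-Trudi formula identifies $\tau$ with the polynomial $\tau(s,n)$ from the introduction. We write
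$$\langle F\rangle_i:=\sum_{n\geq 1}\partial_s^{\,i}\bigl(Fe^{y(n+s)}\bigr)_{|s=u=v=0},$$
we use subscripts for partial derivatives, and we denote by $\mathrm{CT}$ the constant term at $y=0$.

\begin{theorem}\label{residue}
If $\deg(F)=3g-3$, then $\int F=4^{1-g}\,\mathrm{CT}\langle F\rangle_g$. If $\deg(F)=3g-2$, then
\begin{align*}
24\cdot 4^{g-1}\int F=\ &\kappa\cdot\mathrm{CT}\Bigl(-\langle F\rangle_{g+1}+\langle 12F_u+3F_v\rangle_{g-2}-5\langle F_{uu}\rangle_{g-3}\Bigr)\\
+\ &\delta\cdot\mathrm{CT}\Bigl(\langle F\rangle_{g+1}-6\langle F\rangle_{g-1}-\langle F_v\rangle_{g-2}+\langle F_{uu}\rangle_{g-3}\Bigr).
\end{align*}
\end{theorem}

The first assertion is a form of Witten's formula \cite{W}. We determine the two coefficients in the second by working, in cohomology, with two families.

\smallskip
\noindent\textbf{(a)} The universal curve over $\cM_g$. Here $\delta=0$ and $\kappa\neq0$.

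\smallskip
\noindent\textbf{(b)} The curves $C=\tilde C/p\sim q$ over $\cM_{g-1,2}$. Here $\kappa$ and $\delta=-\psi_p-\psi_q$ are independent, and we compute modulo $\kappa$. We replace symplectic sheaves by pairs $(\tilde E,\Lambda)$, where $\tilde E$ is a bundle on $\tilde C$ with determinant $\omega_{\tilde C}(p+q)$ and $\Lambda\subset\tilde E_p\oplus\tilde E_q$ is Lagrangian for the residue form. The sections of $\tilde E$ whose values at $p$ and $q$ lie in $\Lambda$ form a symplectic sheaf $E$ on $C$. These pairs form a smooth stack. The morphism $(\tilde E,\Lambda)\mapsto E$ is projective, and it is an isomorphism over the locally free locus.

\smallskip
In both cases $\psi$ is the class of $\omega_C$, of degree $\chi:=2g-2$. In case (b) it is trivial along $p$ and $q$.

For $i\geq1$, the class $\mathrm{ch}_iR\pi_*(E\otimes\omega^m)$ is a polynomial in $m$. We call its coefficients \emph{tautological generators}. They include the $p_i$, up to scalars.

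Let $J_n$ be the space parameterizing objects with a decomposition $E=A\oplus A^*$, where $\chi(A)=n$. The group $\mathbb C^*$ acts on $A$ and $A^*$ with weights $x$ and $-x$, and we denote by $N_n$ the virtual normal bundle of $J_n$. In case (a) we set $\xi:=c_1(A)-\psi/2$. In case (b) we use the corresponding summand $\tilde A$ of $\tilde E$ in place of $A$. The exponential of a linear combination of tautological generators restricts to $J_n$ as
$$\mathbf e=\exp\Bigl(\sum_m h_m\, m!\,\mathrm{ch}_m(R\pi_*A)+\pi_*\bigl(\psi f(\xi)+\psi^2f_2(\xi)+\cdots\bigr)\Bigr),$$
where $h(x)=\sum h_mx^m$ is odd and $f,f_2$ are even. We put $\phi:=f-\log(2x)$.

\begin{proposition}\label{abelian}
Set $\Phi:=(h')^ge^{nh+\chi\phi}$. In cases (a) and (b), up to a derivative with respect to $x$ and classes of codimension at least $2$ on the base, one has
$$\int_{J_n}\frac{\mathbf e}{e(N_n)}=-\Phi\cdot(1+\kappa K+\delta D),$$
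where
\begin{align*}
K&=f_2-\frac{h'}{24}+\frac{\phi''-\phi'^2}{2h'}-\frac{\phi'h''}{2h'^2}+\frac{h'''}{8h'^2}-\frac{5h''^2}{24h'^3},\\
D&=\frac{h'}{24}-\frac{h'''}{24h'^2}+\frac{h''^2}{24h'^3}-\frac{1}{4x^2h'}.
\end{align*}
\end{proposition}

\begin{proof}
On the Picard variety of the smooth curve, of genus $\gamma=g$ or $\gamma=g-1$, we write $\xi=x+\ell+n\psi/\chi$, normalized by $\pi_*(\psi\ell)=0$. Up to isogeny, $\ell$ is the Poincar\'e class and $\theta:=-\frac12\pi_*(\ell^2)$ is the symmetric theta class. Thus $\theta^i$ has push-forward $\gamma!$ if $i=\gamma$, and $0$ otherwise.

Translating $\theta$ by rational combinations of the sections $a_i-\psi/\chi$, where the $a_i$ are points of the curve, yields Wick's rule. It says that the push-forward of $e^{-h'\theta}\ell(a_1)\cdots\ell(a_{l})$ is $(-h')^{\gamma}$ times the sum, over all pairings of the points, of the product of the classes $-G(a_i,a_{i'})/h'$, where
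$$G(a,b):=\Delta-\frac{\psi_a+\psi_b}{\chi}+\frac{\kappa}{\chi^2}.$$
A factor $\pi_*(\psi^i\ell^l)$ therefore contributes codimension $i+l/2-1$ on the base. In codimension $1$ we only meet $\kappa$, $\pi_*(\psi\ell^2)$, $\pi_*(\ell^4)$ and $\pi_*(\ell^3)^2$, together with terms involving $\ell(p)$ and $\ell(q)$ in case (b). Let $W$ be a primitive of $h$.

\smallskip
\noindent\emph{Case (a).} By Grothendieck-Riemann-Roch, the first sum in $\mathbf e$ is $\pi_*W(\xi)-\kappa h'/24$. We have $N_n=-R\pi_*(A^2\omega^{-1}\oplus A^{-2}\omega)$, so to the required order
\begin{equation}\label{euler}
e(N_n)^{-1}=(-1)^{g-1}\exp\bigl(-\pi_*(\psi\log 2\xi)\bigr).
\end{equation}
From the definition of $G$ one finds
$$\int_a\psi\, G(a,a)=-\frac{\chi+1}{\chi}\kappa,\quad \int_aG(a,a)^2=\frac{\chi+2}{\chi}\kappa,\quad\int_{a,b}G(a,b)^3=\frac{\chi+3}{\chi}\kappa,$$
and $\int_{a,b}G(a,a)G(a,b)G(b,b)=0$. With $\tilde\phi:=\phi+nh/\chi$, the coefficient of $-\Phi\kappa$ is therefore
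$$f_2-\frac{h'}{24}+\frac{n\phi'}{\chi}+\frac{n^2h'}{2\chi^2}+\frac{\chi+1}{2\chi}\frac{\tilde\phi''}{h'}+\frac{\chi+2}{8\chi}\frac{h'''}{h'^2}-\frac{\chi+3}{12\chi}\frac{h''^2}{h'^3}.$$
Subtracting $\Phi^{-1}\partial_x\bigl(\Phi\cdot(\frac{h''}{4\chi h'^2}+\frac{\tilde\phi'}{2\chi h'})\bigr)$ leaves $K$.

\smallskip
\noindent\emph{Case (b).} The deformations of $\tilde E$ contribute to $e(N_n)^{-1}$ the expression (\ref{euler}) multiplied by $-4\xi_p\xi_q$. The invariant Lagrangians $\Lambda$ form a projective line and two isolated points.

Along the line, $A$ is the kernel of the map from $\tilde A$ to a rank $1$ quotient of $\tilde A_p\oplus\tilde A_q$, of class $z$. The moving part of $\Sym^2\Lambda^{\vee}$ has Euler class $-4z(\xi_p+\xi_q-z)=-4\xi_p\xi_q$. So (\ref{euler}) holds unchanged. The first sum in $\mathbf e$ equals
$$\pi_*W(\xi)+\frac{h(\xi_p)+h(\xi_q)}{2}+\frac{\delta h'}{12}-h(z).$$
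Integrating the exponential of the second and fourth terms over the line gives
$$-\frac{2\sinh\frac12\bigl(h(\xi_p)-h(\xi_q)\bigr)}{\xi_p-\xi_q},$$
whose expansion is
$$-h'\Bigl(1+\frac{h''}{2h'}(\ell_p+\ell_q)+\frac{h'''}{6h'}(\ell_p^2+\ell_p\ell_q+\ell_q^2)+\frac{h'^2}{24}(\ell_p-\ell_q)^2+\cdots\Bigr).$$
Modulo $\kappa$ we have $G(p,q)=\int_a\psi\,G(a,a)=0$. Each of the following classes equals $\delta$:
$$G(p,p)+G(q,q),\quad \int_a\bigl(G(p,a)+G(q,a)\bigr)G(a,a),\quad \int_aG(a,a)^2,$$
$$\int_{a,b}G(a,b)^3,\quad\int_{a,b}G(a,a)G(a,b)G(b,b).$$
We collect, in this order, the Riemann-Roch term, the terms quadratic in $\ell_p$ and $\ell_q$, the linear term times $\pi_*(\ell^3)$, the term $\pi_*(\ell^4)$ and the term $\pi_*(\ell^3)^2$. The coefficient of $-\Phi\delta$ is
$$\frac{h'}{12}-\Bigl(\frac{h'}{24}+\frac{h'''}{6h'^2}\Bigr)+\frac{h''^2}{4h'^3}+\frac{h'''}{8h'^2}-\frac{5h''^2}{24h'^3},$$
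which gives the first three terms of $D$.

At the isolated points, $A$ is the push-forward of a line bundle $A_0$ on $\tilde C$. Either $\tilde A=A_0$ and $\Lambda=\tilde A_p\oplus\tilde A_q$, or $\tilde A=A_0(p+q)$ and $\Lambda$ is the complementary summand. The class $\mathbf e$ and the factor (\ref{euler}) are the same at both points. If $w:=c_1(A_{0|p})+c_1(A_{0|q})$, the remaining factors $-4\xi_p\xi_q/e(\Sym^2\Lambda^{\vee})$ add up to
$$\frac1w-\frac1{w+\delta}=\frac{\delta}{4x^2}+\cdots.$$
The Picard variety contributes $(-h')^{g-1}$, and we obtain the last term of $D$.
\end{proof}

\begin{lemma}\label{vanish}
The derivative $\partial_s^i\partial_u^{i'}\partial_v^{i''}\tau$ vanishes at $n=s=u=v=0$ whenever $i+2i'+3i''\leq g+1$.
\end{lemma}

\begin{proof}
Consider the universal homomorphism $K_0\rightarrow K_1$ between bundles of the same large rank, and twist it by a line bundle of class $x$. Its direct sum with its transpose is a symmetric map. This map has corank at least $k$ along a locus which does not depend on the twist and has codimension $\lceil k/2\rceil^2\geq 4(k-4)\geq g+2$.

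The class $\tau$, evaluated on the power sums of $(K_0-K_1)\otimes\OO(x)$, is supported on this locus. As a polynomial in $x$, it therefore has coefficients of degree at least $g+2$ in the classes $\mathrm{ch}_i(K_0-K_1)$. In (\ref{subst}) the variables $n,s,u,v$ stand for $\mathrm{ch}_0,\ldots,\mathrm{ch}_3$, with $x=1$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{residue}.} We fix $m\gg0$ and set $r:=2m\chi$. For a non-integer $\epsilon>0$, let $\cP_{\epsilon}$ parameterize symplectic sheaves $E$ with a line $l\subset H^0(E\otimes\omega^m)$, subject to the following stability condition. Every saturated rank $1$ subsheaf $A$ has $\chi(A)<\epsilon$, and $\chi(A)<-\epsilon$ if $l\subset H^0(A\otimes\omega^m)$.

This space is closed in a moduli space of stable pairs (cf. \cite{Th1}, \cite{LP}), so it is projective over $\cM_g^{\circ}$. It is empty for large $\epsilon$. Its versions for the families (a) and (b) are smooth, because the product in $\Sym^2E$ of two non-zero rational sections is non-zero. We write $t:=c_1(l^{\vee})$.

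The space $\cP_{1/2}$ is open in a $\PP^{r-1}$-bundle over the stack of semistable sheaves, and it contains every fibre over the stable locus. In particular it is flat over $\cM_g^{\circ}$, so that push-forwards from it can be computed on the families (a) and (b). Let $\Psi$ be a polynomial in the tautological generators, homogeneous of degree $i<r$. By Lemma \ref{sub}, the push-forward of $F\Psi\,t^{r-1-i}$ to $\mt_g$ is $\int F$ if $\Psi=1$, and $0$ if $i>0$. The same then holds over $\cM_g^{\circ}$.

The walls are the positive integers $n$. The polystable pairs on the wall $n$ are those with $E=A\oplus A^*$, where $\chi(A)=n$ and $l\subset H^0(A^*\otimes\omega^m)$. We apply localization on the master space of each wall (cf. \cite{Th2}, \cite{Mo}), pulled back to the pairs $(\tilde E,\Lambda)$ in case (b). The integral over the choice of $l$ is a residue at $t=x$. We find that the push-forward above equals
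$$-2\sum_{n\geq1}\Res_{t=1}\ a_n(1,t)\,dt,\qquad a_n(x,t):=\int_{J_n}\frac{F\Psi\,t^{r-1-i}}{e(N_n)\,e\bigl(R\pi_*(E\otimes\omega^m)\otimes l^{\vee}\bigr)}.$$
The factor $2$ comes from the generic automorphism $-1$. We retain only the component of $a_n$ of the relevant codimension on the base, which is homogeneous of degree $-2$ in $(x,t)$. By Euler's relation, derivatives with respect to $x$ have no residue in $t$. We may thus replace $a_n$ by the expression obtained from Proposition \ref{abelian}, letting $F\Psi$ act by differentiation with respect to the coefficients of $h$, $f$ and $f_2$.

Now $a_n$ is the product of $\bigl(\frac{t-x}{t+x}\bigr)^n$ with a polynomial in $n$, and $a_{-n}(x,t)=a_n(-x,t)$. Lemma \ref{vanish} gives $a_0=0$. The rational function $R:=\sum_{n\geq1}a_n$ therefore satisfies $R(x,t)+R(-x,t)=-a_0=0$. The form $R(1,t)\,dt$ has poles only at $t=\pm1$ and $t=\infty$, and its residues at $\pm1$ are equal. By the residue theorem, the push-forward is $-\Res_{x=0}R(x,1)\,dx$.

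Finally we choose $\Psi$ inhomogeneous, with constant term $1$ and of degree at most $i_0$, so that
$$\Psi\cdot c\bigl(R\pi_*(E\otimes\omega^m)\bigr)^{-1}=e^{-2p_1}(1+\Psi'),$$
where $\Psi'$ consists of monomials of degree greater than $i_0$ in the generators other than $p_1$. The contribution of such a monomial to $R(x,1)$ vanishes at $x=0$ to an order which tends to infinity with its degree, independently of $m$. If we take first $i_0$ and then $m$ large, $\Psi'$ does not contribute.

Hence $\int F$ is obtained by applying $F(\partial/\partial h_1,\partial/\partial h_3,\ldots)$ to
$$\Res_{x=0}\ \frac{(h')^g}{(2x)^{2g-2}}\sum_{n\geq1}e^{nh}\,(1+\kappa K+\delta D)\,dx$$
and evaluating at $h=-2x$ and $f=f_2=0$. In this case $\phi'=-1/x$ and $\phi''=\phi'^2$. By homogeneity we may set $x=1$ and $h=yx$, and take the constant term in $y$. Multiplication by $h'$, $h''$ and $h'''$ becomes the action of $\partial_s$, $\partial_u$ and $\partial_v$ on $Fe^{yp_1}$. This gives the stated formulas. \hfill $\Box$

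\section{The class $\KK_{g,k}$ and the Kodaira dimension of $\mm_{21}$}

We first eliminate the variables $u$ and $v$.

\begin{lemma}\label{identities}
For $u=v=0$ the following identities hold:
\begin{align*}
s\tau_u&=M\tau-(n+s)\tau_s,\\
s\tau_{uu}+\tau_v&=(M-2)\tau_u-(n+s)\tau_{us},\\
s(\tau_u-\tau_v)&=2\tau_{ss}+2(n+s)\tau_u.
\end{align*}
\end{lemma}

\begin{proof}
Write $\partial_m:=\partial/\partial p_m$. For $v=0$, Euler's relation $\sum mp_m\partial_m\tau=M\tau$ reads
$$(n+s)\tau_s+(s+2u)\tau_u+u\tau_v=M\tau.$$
This relation and its derivative with respect to $u$ give the first two identities.

The Virasoro operator $\sum_m(m+i)p_m\partial_{m+i}+\frac12\sum_{m+m'=i}mm'\partial_m\partial_{m'}$ sends a Schur function to a combination of those obtained by removing a border strip of length $i$ (cf. \cite{KR}, Lectures 4 and 5). All hooks of the staircase partition have odd length, so this operator kills $\tau$ for even $i>0$. Summing over these values of $i$ and substituting $p_m=n+ms$ gives $\tau_{ss}+n\tau_u+\frac s2(\tau_u+\tau_v)=0$, which is the third identity.
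\end{proof}

\noindent\emph{Proof of Theorem \ref{class}.} We apply Theorem \ref{residue} to $F=(-1)^M2^k\tau p_1^j$. Multiplication by $p_1=n+s$ acts on $\langle\ \cdot\ \rangle_i$ as $\partial_y$, and for any polynomial $H$ we have
$$\langle sH\rangle_i=i\langle H\rangle_{i-1},\qquad\langle H_s\rangle_i=\langle H\rangle_{i+1}-y\langle H\rangle_i.$$
Define $U_i$, $V_i$ and $W_i$ in the same way as $Z_i$, with $\tau_u$, $\tau_v$ and $\tau_{uu}$ in place of $\tau$. We set $u_0:=\{U_{g-2}\}$, $u_1:=\{U'_{g-1}\}$, $v_0:=\{V_{g-2}\}$ and $w_0:=\{W_{g-3}\}$. Then $\sigma_*(p_1^j\cap[\cB]^{\vir})=(\alpha\kappa+\beta\delta)/24$, where
$$\alpha=-a+12u_0+3v_0-5w_0,\qquad\beta=a-6\{Z_{g-1}\}-v_0+w_0.$$
Since $M+j=3g-2$, Lemma \ref{identities} yields
\begin{align*}
(g-1)u_0&=(3g-1)\{Z_{g-1}\}-\{Z_g'\},\\
gu_1&=3g\{Z_g'\}-b,\\
(g-2)w_0+v_0&=(3g-3)u_0-u_1,\\
(g-1)(u_0-v_0)&=2\bigl(a-2c+\{y^2Z_{g-1}\}\bigr)+2u_1.
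\end{align*}
Eliminating $u_0,u_1,v_0$ and $w_0$, we obtain
$$(g-2)\beta=ga-b/g-4c+d\quad\mbox{ and }\quad(g-1)\alpha+(g+3)\beta=8c-2d.$$
The first part of Theorem \ref{residue} gives $j\,\sigma_*(p_1^{j-1}\cap[\cB]^{\vir})=c$. We conclude by (\ref{L}). \hfill $\Box$

\smallskip
The numbers $a,b,c,d$ are finite sums, which are read off from the coefficients of $\tau(s,n)$ and from the expansion
$$\sum_{n\geq1}n^me^{ny}=\frac{m!}{(-y)^{m+1}}+\sum_{i\geq0}\zeta(-m-i)\frac{y^i}{i!}.$$
Their values in the first cases are as follows:

{\small
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|cccc}
$(g,k)$ & $a$ & $b$ & $c$ & $d$\\ \hline
$(13,8)$ & $46$ & $-416$ & $3$ & $-24$\\
$(14,8)$ & $-2837$ & $47740$ & $-416$ & $1912$\\
$(16,9)$ & $346$ & $-6192$ & $11$ & $-237$\\
$(17,9)$ & $-\frac{884461}{16}$ & $\frac{24177995}{16}$ & $-6192$ & $46959$\\
$(18,9)$ & $\frac{248084483}{16}$ & $-\frac{18286399377}{32}$ & $\frac{169245965}{64}$ & $-\frac{962446813}{64}$\\
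$(20,10)$ & $371988$ & $-14637600$ & $25878$ & $-375072$\\
$(21,10)$ & $-177922116$ & $9051417648$ & $-21956400$ & $203424888$
\end{tabular}
\end{center}}

\noindent Substituting them in Theorem \ref{class}, we obtain
\begin{align*}
\KK_{13,8}&=54\lambda-8\delta,&\KK_{18,9}&=2401200350\lambda-365694568\delta,\\
\KK_{14,8}&=4792\lambda-710\delta,&\KK_{20,10}&=54\,(146939\lambda-22946\delta),\\
\KK_{16,9}&=550\lambda-84\delta,&\KK_{21,10}&=4374\,(26512217\lambda-4134317\delta).\\
\KK_{17,9}&=912960\lambda-139249\delta,
\end{align*}

\begin{remark}
These numbers admit several independent checks. For $\rho=0$, the number $c$ is the degree of $\sigma$, and the values $3$ and $11$ are those found in \cite{FJP1} and \cite{FV}. The classes in genus $16$, $20$ and $21$ agree with the ones obtained in \cite{F2}.

The formula also makes sense for $\rho=-1$. For $(g,k)=(10,7)$ one has $(a,b,c,d)=(-8,20,0,2)$, which gives the class $7\lambda-\delta$ of the $K3$ divisor \cite{FP}. For $(g,k)=(19,10)$ one has $(a,b,c,d)=(-1282,34504,0,1048)$, which gives the class $845\lambda-132\delta$ from \cite{F2}.
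\end{remark}

To pass from $\mt_g$ to $\mm_g$ we use the following result of \cite{FP} (Theorem 1.1 and Corollary 1.2). Suppose that $g\leq23$ and that $D\equiv a\lambda-\sum b_i\delta_i$ is the closure of an effective divisor on $\cM_g$ with $a\leq 6.9\,b_0$. Then $b_1\geq12b_0-a$ and $b_i\geq b_0$ for all $i$. In particular $s(D)=a/b_0$. Together with Theorem \ref{psef} and the list above, this proves Corollary \ref{bounds}.

\smallskip
\noindent\emph{Proof of Theorem \ref{main21}.} The class $\KK_{21,10}$ is pseudo-effective, and
$$\frac{26512217}{4134317}=6.412\ldots<\frac{13}{2}.$$
Hence there is an irreducible divisor on $\cM_{21}$ whose closure $D$ has $a/b_0<13/2$. Using the formula $K_{\mm_g}\equiv13\lambda-2\delta_0-3\delta_1-2\delta_2-\cdots$, we can write
$$K_{\mm_{21}}\equiv\frac2{b_0}D+\Bigl(13-\frac{2a}{b_0}\Bigr)\lambda+\sum_{i\geq1}e_i\delta_i,\qquad e_i\geq0.$$
Since $\lambda$ is big, so is $K_{\mm_{21}}$. Pluricanonical forms extend to any resolution of $\mm_{21}$ (cf. \cite{HM}, Theorem 1), which finishes the proof. \hfill $\Box$

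\section{The slope of $\mm_{13}$}

We construct a covering curve of slope $27/4$ for the Hurwitz divisor $\mm^1_{13,7}$. We use pencils on complete intersections of four quadrics in $\PP^6$, as is done in genus $14$ and $15$ in \cite{Ve}, \cite{BV} and \cite{FV}. The linkage between curves of genus $10$ and $13$ which appears below is also used in \cite{KT}. The proof of the first proposition follows the extension method of Green and Lazarsfeld \cite{GL}.

\begin{proposition}\label{quadrics}
Let $B$ be a general curve of genus $10$ and let $D_0$ be a general effective divisor of degree $3$ on $B$. Then $K_B(-D_0)$ embeds $B$ in $\PP^6$ as a curve of degree $15$. This curve lies on exactly $7$ independent quadrics, and they cut it out scheme-theoretically.
\end{proposition}

\begin{proof}
The line bundle is very ample because $B$ has gonality $6$. Let $D$ be either $D_0$ or $D_0+p$, with $p\in B$ arbitrary, and set $A:=K_B(-D)$. A non-zero functional $e\in H^0(A^2)^{\vee}$ defines an extension
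$$0\longrightarrow\OO_B(D)\longrightarrow E\longrightarrow A\longrightarrow0$$
with $h^0(E)=11-\deg(D)-\mathrm{rk}(e)$, where $\mathrm{rk}(e)$ is the rank of the induced quadratic form on $H^0(A)$.

Suppose that $h^0(E)\geq7$. Since $\binom82>27$, Teixidor's theorem shows that $E$ is not stable. Hence it has a subbundle $A(-Z)$ of degree at least $9$, where $Z\neq0$ is effective and $e$ vanishes on $H^0(A^2(-Z))$. The line bundle $N:=\OO_B(D+Z)$ has degree at most $9$ and satisfies
$$7\leq h^0(N)+h^0(K_B\otimes N^{\vee})=2h^0(N)+9-\deg(N).$$
The curve $B$ has no $\mathfrak g^1_5$, $\mathfrak g^2_8$ or $\mathfrak g^3_9$, and $D_0$ lies in no member of one of its finitely many pencils $\mathfrak g^1_6$. Thus $\deg(N)=4$, that is, $D=D_0$ and $e$ is evaluation at a point.

It follows that $\Sym^2H^0(A)\rightarrow H^0(A^2)$ is surjective in all cases. For $D=D_0$ this gives $28-21=7$ quadrics. A point in their base locus defines a functional of rank $1$, so it lies on $B$. A tangent vector to the base scheme at $p\in B$ defines a functional vanishing on the image of $\Sym^2H^0(A(-p))$. By the case $D=D_0+p$, this image is $H^0(A^2(-2p))$, so the vector is tangent to $B$.
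\end{proof}

The quadrics define a morphism $\varphi:\mathrm{Bl}_B(\PP^6)\rightarrow\PP^6$. Four general sections of the globally generated rank $5$ bundle $N_B^{\vee}(2)$ are everywhere independent. Hence the inverse image of a general plane $\Pi$ is isomorphic to a smooth complete intersection $S\subset\PP^6$ of four quadrics containing $B$. We have
$$K_S=H,\qquad H^2=16,\qquad\chi(\OO_S)=8,\qquad c_2(S)=80,\qquad\OO_B(B)=\OO_B(D_0).$$
The class $C:=2H-B$ moves in a base point free net, which defines the map $S\rightarrow\Pi$. It satisfies $C^2=7$ and $H\cdot C=17$, so its members have arithmetic genus $13$.

\begin{proposition}\label{pencil}
A general pencil in $|C|$ consists of stable curves without disconnecting nodes. The induced curves $\Gamma\subset\mm_{13}$ cover $\mm^1_{13,7}$, and
$$\Gamma\cdot\lambda=20,\qquad\Gamma\cdot\delta_0=135,\qquad\Gamma\cdot\delta_i=0\ \mbox{ for }i\geq1.$$
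\end{proposition}

\begin{proof}
We first show that $S\rightarrow\Pi$ is finite. Otherwise $\varphi$ contracts a prime divisor onto a fourfold. This divisor cuts on $S$ a reduced curve $R$ with class in $\mathbb ZH+\mathbb ZC$ and with $R\cdot C=0$. Then $R\equiv m(17C-7H)$ has degree $177m>0$, and
$$\chi(\OO_R)=\frac{1239m^2-177m}{2}>177m.$$
This is impossible, since $\chi(\OO_R)$ is at most the number of components of $R$.

Every member $C$ of the net is therefore a finite flat cover of degree $7$ of a line, and all but finitely many members are reduced. Riemann-Roch gives $H^1(S,\OO_S(C))=0$. It follows that each member is embedded by the complete linear series $|\omega_C\otimes\varphi^*\OO(-1)|$. Each member lies on $4+h^0(S,\OO_S(B))=6$ quadrics.

Let $\Sigma$ be the space of choices of $B$, $D_0$, $\Pi$ and a parameterized line in $\Pi$, so that $\dim(\Sigma)=27+3+12+5=47$. It maps to the space $\mathcal H$ of degree $7$ covers of $\PP^1$ by reduced curves of arithmetic genus $13$ with planar singularities. A cover determines $C\subset\PP^6$ up to projective equivalence. A flag of a $4$-dimensional and a $5$-dimensional space of quadrics containing $C$ then determines $S$ and $B$. So the fibres of $\Sigma\rightarrow\mathcal H$ have dimension at most $9$.

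Deformations of a finite, generically \'etale cover are local at the branch points, and a function extends over every deformation of a curve germ. Hence $\mathcal H$ is smooth of dimension $38$, and it maps smoothly to the product of the versal deformation spaces of the singularities of $C$. In particular, non-nodal curves form a locus of dimension at most $36$ in $\mathcal H$, and so of codimension at least $2$ in $\Sigma$. A general pencil avoids this locus. Its members are stable, since $H+C$ is ample. As $47-9=38$, the space $\Sigma$ dominates the Hurwitz space, so the curves $\Gamma$ cover $\mm^1_{13,7}$.

Suppose that $C=C_1+C_2$ with $C_1\cdot C_2=1$, and put $d_i:=C\cdot C_i>0$. The Hodge index theorem gives $d_1d_2\leq7$, so we may assume that $d_1=1$. Then $C_1$ maps isomorphically onto a line and $C_1^2=0$. This contradicts the ampleness of $K_S$, so there are no disconnecting nodes. Finally,
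$$\Gamma\cdot\lambda=\chi(\OO_S)+12=20\quad\mbox{ and }\quad\Gamma\cdot\delta_0=c_2(S)+7+4\cdot12=135.\qedhere$$
\end{proof}

\noindent\emph{Proof of Theorem \ref{main13}.} The class of the irreducible divisor $\mm^1_{13,7}$ is $6(48\lambda-7\delta_0-\cdots)$ (cf. \cite{HM}), so $\Gamma\cdot\mm^1_{13,7}=90>0$. A general $\Gamma$ is contained in no other given irreducible divisor. Therefore every effective divisor $D\equiv a\lambda-\sum b_i\delta_i$ satisfies $20a-135b_0\geq0$, which shows that $s(\mm_{13})\geq27/4$.

By Theorem \ref{psef}, the class $\KK_{13,8}=54\lambda-8\delta$ is represented by a non-zero effective $\mathbb Q$-divisor supported on the locus over which $\sigma$ is not \'etale. Its closure has degree $54\cdot20-8\cdot135=0$ on $\Gamma$, so each of its components has degree $0$ on $\Gamma$. In particular $\Delta_0$ is not among them. They are thus components of the Mukai-Petri divisor with $a/b_0=27/4$, and by the result of \cite{FP} quoted in Section 3 they have slope $27/4$. \hfill $\Box$

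\end{document}
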